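\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[colorlinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand\themaintheorem{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb R}
\newcommand\bZ{\mathbb Z}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\sm{\smallsetminus}
\newcommand\define[1]{\emph{#1}}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\supp{supp}

\title[Topological liquids are gauge theories]{Topological liquids in three or more dimensions are gauge theories}
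\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that if $\omega$ is a state of a spin system on $\bZ^d$, $d\geq 3$, which satisfies the entanglement bootstrap axioms, then $\omega\otimes\bar\omega$ is obtained from a product state by finitely many finite-depth circuits and gaugings of finite on-site symmetries. If $\omega$ has no particles, only abelian higher-form symmetries occur, and $\omega$ can be prepared in constant depth with $d-3$ rounds of measurement.
\end{abstract}
\maketitle

\section{Introduction}

Many topological phases in two spatial dimensions have nothing to do with finite groups. In three or more dimensions, every phase with mobile excitations is expected to be a finite gauge theory, possibly twisted and possibly with higher-form gauge fields. The evidence is categorical. One postulates that the operators of the phase form a higher fusion category, removes the line operators using the theorem of Deligne and Doplicher--Roberts \cite{Del,DR}, and applies the theorem of Johnson-Freyd and Yu that surface operators are then grouplike \cite{JFY}. This strategy classifies topological orders in three and four spatial dimensions \cite{LKW,LW,JF,JFY2}, and underlies the classification of fusion $2$-categories \cite{F2C}. Johnson-Freyd and Reutter have announced an extension to all dimensions. But a phase of matter is a class of wavefunctions modulo finite-depth circuits, and the categorical results do not produce circuits. Our purpose is to prove the expectation for wavefunctions, in every dimension $d\geq3$.

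We call a state $\omega$ on $\bZ^d$ \define{liquid} if it satisfies the two entropy identities of the entanglement bootstrap \cite{SKK,SHM} (Definition~\ref{def-liquid}). They express a strict area law. No category, Hamiltonian or translation symmetry is assumed. For $1\leq k\leq d-1$, a liquid state has a finite set $A_k$ of superselection sectors on a thickened $k$-sphere. The elements of $A_{d-1}$ are the \define{particles}, and we write $\cD^2$ for the sum of the squares of their quantum dimensions. We say that $\omega$ has \define{no particles} if $A_{d-1}$ contains only the vacuum. We call $\omega$ \define{grouplike} if the sectors in each $A_k$ fuse in a unique way (Definition~\ref{def-grouplike}). Fusion then makes each $A_k$ a finite abelian group.

\begin{maintheorem}\label{thmA}
Let $\omega$ be a liquid state on $\bZ^d$, $d\geq3$. If $\omega$ has no particles, then it is grouplike and $A_1=A_{d-1}=0$. In general, $\omega$ is obtained from a grouplike liquid state by finite-depth circuits and finitely many gaugings of ordinary on-site symmetries, whose groups satisfy $|\Gamma_1|\cdots|\Gamma_n|\leq\cD^2$.
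\end{maintheorem}

To describe the grouplike states we stack $\omega$ with its complex conjugate $\bar\omega$, which cancels any invertible factor.

\begin{maintheorem}\label{thmB}
If $\omega$ is a grouplike liquid state on $\bZ^d$, $d\geq3$, then $\omega\otimes\bar\omega$ is obtained from a product state by finite-depth circuits and $d-1$ gaugings. The $k$th gauges an on-site $(d-k-1)$-form symmetry with group $\widehat A_k=\hom(A_k,\mathrm U(1))$.

Consequently, for every liquid state $\omega$ in dimension $d\geq3$, the state $\omega\otimes\bar\omega$ is obtained from a product state by finitely many finite-depth circuits and gaugings of finite on-site symmetries.
\end{maintheorem}

For example, suppose that $\omega$ has no particles. If $d=3$, then $\omega$ is invertible. If $d=4$, then $\omega\otimes\bar\omega$ is a twisted abelian $2$-form gauge theory: up to a circuit, it is the gauging of a $1$-form symmetry of a state prepared by a circuit.

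\begin{maincorollary}\label{corC}
Suppose that the groups $\Gamma_i$ are solvable, as they are whenever $\cD^2<60$. Then the restriction of $\omega$ to any finite set can be prepared exactly and deterministically by a local circuit with measurements and classical feedforward, in depth independent of the set. If $\omega$ has no particles, then $d-3$ rounds of measurement suffice.
\end{maincorollary}

\begin{rem}
We treat bosonic spin systems for which the axioms hold exactly. The conclusions pass to all states connected to these by circuits. We do not prove that every phase with mobile excitations contains a liquid state, and we do not decide when two sequences of gaugings give the same phase. Note also that ``grouplike'' concerns only what spheres can detect. In dimension $d\geq5$ there are models with no particles but with non-abelian extended excitations \cite{HKZ}.
\end{rem}

The closest results on the lattice are two-dimensional. Kim and Ranard mapped entanglement bootstrap states with gappable boundary to string-nets \cite{KR}, and \cite{2D} classifies states up to invertible ones by their anyons. A circuit-invariant form of the axioms is developed in \cite{KKR2}. In higher dimensions, Huang, McGreevy and Shi derived sectors, fusion rules and remote detectability from the axioms \cite{HMS,SHM}. Our Proposition~\ref{prop-dual} adapts their use of immersions, and the equality of the two sums in Lemma~\ref{lem-kappa} is an instance of their matching of total quantum dimensions. Building a state cell by cell with recovery maps goes back to \cite{SM}; see also \cite{KKR}. We show that gauging removes the obstruction to this procedure. Gauging solvable groups by measurement is due to \cite{TVV}; see also \cite{BKKK}. We do not use Deligne's theorem. The groups $\Gamma_i$ come from comparing reference frames made of fluxes, in the spirit of the ``bureau of standards'' of \cite{LP} and of the construction of a Galois closure.

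Section~\ref{sec-liquid} gives the definitions and reviews the tools of the entanglement bootstrap. Theorem~\ref{thmA} is proved in \S\ref{sec-A}. Theorem~\ref{thmB} and Corollary~\ref{corC} are proved in \S\ref{sec-B}.

\section{Liquid states and their sectors}\label{sec-liquid}

The lemmas in this section are versions of results of \cite{SKK,HMS,SHM}. We include proofs because we need them in all dimensions and with uniform constants.

Throughout, $d\geq3$, and the sites of $\bZ^d$ carry Hilbert spaces of bounded dimension. For bounded $X\subset\bR^d$, let $\cH_X$ be the Hilbert space of the sites in $X$, and let $\rho_X$ be the density matrix of $\omega$ on it. We call $\rho$ the \define{vacuum}. Juxtaposition denotes disjoint union; sites on a common boundary are given to one side. Put $S(C|B)=S(BC)-S(B)$ and $I(A:C|B)=S(C|B)-S(C|AB)$. Strong subadditivity \cite{LR} says that every state satisfies
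\begin{equation}\label{ssa}
S(C|B)\;\geq\; S(C|AB)\;\geq\;-S(C|D)
\end{equation}
for disjoint $A,B,C,D$. The condition $I(A:C|B)=0$ persists when parts of $A$ or $C$ are discarded or moved into $B$. By \cite{HJPW}, it holds for $\sigma$ exactly when there is a decomposition $\cH_B=\bigoplus_j B_j'\otimes B_j''$ with
\begin{equation}\label{markov}
\sigma_{ABC}=\bigoplus_j p_j\,\sigma_{AB_j'}\otimes\sigma_{B_j''C},\qquad\text{and then}\qquad
\sigma_{ABC}^t=\sigma_{BC}^t\,\sigma_B^{-t}\,\sigma_{AB}^t.
\end{equation}
Powers are taken on supports. Regard $\sqrt{\sigma_X}$ as a unit vector in $\cH_X\otimes\bar\cH_X$. The case $t=1/2$ says that $\sqrt{\sigma_{ABC}}$ is the image of $\sqrt{\sigma_{AB}}$ under an isometry $\cH_B\to\cH_{BC}\otimes\bar\cH_C$ depending only on $\sigma_{BC}$. Discarding $\bar\cH_C$ gives the \define{Petz channel}. Conversely, if some channel on $B$ takes $\sigma_{AB}$ to $\sigma_{ABC}$, then $I(A:C|B)=0$.

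\begin{definition}\label{def-liquid}
A partition $BD$ of the sites $w\neq v$ within distance $r$ of $v$ is \define{admissible} if some nonzero linear form $\xi$ has $\xi(w-v)\leq0$ on $B$ and $\xi(w-v)\geq0$ on $D$. The state $\omega$ is \define{liquid} if the following hold.
\begin{itemize}
\item[(A0)] For every $t$ there is a $t'$ such that $S(C|B)=-S(C)$ whenever $C$ and $BC$ are concentric balls of radii $t$ and $t'$.
\item[(A1)] There is an $r$ such that $S(v|B)+S(v|D)=0$ for every site $v$ and every admissible partition. The same holds, with a possibly different $r$, after the sites are grouped into cubical blocks of any fixed size.
\end{itemize}
\end{definition}

These are instances of the usual axioms, imposed at all scales, when the sites are taken to be the cells dual to the standard triangulation of $\bZ^d$. Axiom (A0) says that $C$ is uncorrelated with any system purifying $BC$.

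A \define{circuit} has finite depth and gates of bounded range. It may add and remove boundedly many ancillas per site, in a fixed product state. To define gauging, divide $\bR^d$ into equal cubes and let $K$ be a box of cubes. Let $1\leq j\leq d$, and let $G$ be a finite group which is abelian if $j<d$. For a labelling $u$ of the $j$-cells of $K$ by $G$, let $\partial u$ be its cellular boundary. When $j=d$ this means $(\partial u)_f=u_c^{-1}u_{c'}$ on the face $f$ between consecutive cubes $c,c'$, with $u=1$ outside $K$.

\begin{definition}
A state $\eta$ is the \define{gauging} of a state $\theta$ if $\theta$ is invariant under the on-site $(d-j)$-form symmetry $u\mapsto wu$, where $\partial w$ is trivial, and $\theta$ and $\eta$ are the limits, along boxes exhausting $\bR^d$, of the normalizations of vectors
\begin{equation}\label{gauge}
\sum_u|u\rangle\otimes\psi_{\partial u}\qquad\text{and}\qquad\sum_u|\partial u\rangle\otimes\psi_{\partial u}.
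\end{equation}
Here $\psi_{\partial u}$ is a vector for the remaining degrees of freedom.
\end{definition}

This is the usual Kramers--Wannier--Wegner map. The expectation of a local operator in the second vector equals that of a fixed local operator in the first, so $\theta$ determines $\eta$.

We next fix some constants. There are finitely many partitions in (A1). Hence there is a $\delta>0$ such that a partition is admissible as soon as some $\xi$ of norm one is $\leq\delta$ on $B$ and $\geq-\delta$ on $D$. Choose $R\geq r$ so large that, within distance $r+\delta$ of a hypersurface of reach at least $R$, the signed distance function is within $\delta/2$ of its linearization on each ball of radius $r$. Let $R'$ correspond to $R$ under (A0).

\begin{definition}
A state $\sigma$ is \define{locally vacuum} on $\Omega$ if $\supp\sigma_b\subset\supp\rho_b$ for every ball $b\subset\Omega$ of radius $R'$.
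\end{definition}

The state $\sigma$ may involve other sites and ancillas. By (A0) it agrees with $\rho$ on the concentric balls of radius $R$. Conditioning on a measurement outside $\Omega$ leaves it locally vacuum on $\Omega$.

A \define{domain} is a compact smooth submanifold of $\bR^d$ of codimension zero; corners are always rounded. We draw figures at unit scale and then magnify them by a factor $\ell$. ``Near $X$'' means on a neighbourhood of $X$ chosen before magnification. Every statement is asserted for $\ell$ above a threshold. The thresholds in the proofs depend only on the constants of Definition~\ref{def-liquid} and on local bounds for the figure, such as curvatures, widths of collars and distances between separated pieces. They do not depend on its position or diameter.

\begin{lemma}[Isotopy]\label{lem-isotopy}
Let $X_t$ be an isotopy of domains, and let $\sigma$ be locally vacuum near the moving part of the boundary. Then $\sqrt{\sigma_{X_1}}$ is obtained from $\sqrt{\sigma_{X_0}}$ by a circuit, and $\sigma_{X_1}$ from $\sigma_{X_0}$ by a channel. Both act near the moving part and are independent of $\sigma$. The depth is bounded in terms of $\ell$ and the speed of the isotopy. The difference $S(X_1)-S(X_0)$ depends neither on $\sigma$ nor on which sites far from the moving part are included in the $X_t$.
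\end{lemma}
\begin{proof}
Divide time into steps in which the magnified boundary moves by less than $\delta/4$. In each step, add or delete the affected sites one at a time. Suppose that we pass between $X$ and $Xv$. The set $X$ cuts the neighbours of $v$ into a partition $BD$, with $B\subset X$, which is admissible by the choice of $R$. By \eqref{ssa} and (A1), $S(v|X)_\sigma=S(v|B)_\rho$. Thus $I(X\sm B:v|B)_\sigma=0$, and the isometry determined by $\rho_{Bv}$, or its inverse, performs the move. Sites which are congruent modulo an integer greater than $2r$ can be treated in parallel.
\end{proof}

\begin{corollary}\label{cor-ball}
If $\sigma$ is locally vacuum near a smoothly embedded ball $X$, then $\sigma_X=\rho_X$, and $X$ is uncorrelated with everything outside that neighbourhood.
\end{corollary}
\begin{proof}
Shrink $X$ within itself to a round ball of radius $R$, on which $\sigma$ and $\rho$ agree. The same argument applies after conditioning on any outside measurement.
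\end{proof}

A \define{neck} in a domain $M$ is given by a smooth function $h:M\to\bR$ such that neither $h$ nor $h|_{\partial M}$ has a critical value in $[-3,3]$. It writes $M=X\cup H$, where $X$ and $H$ are $\{h\leq1\}$ and $\{h\geq-1\}$ with corners rounded. A state is \define{Markov} at the neck if
\[
\Delta:=S(X)+S(H)-S(X\cap H)-S(M)=I(X\sm H:H\sm X\,|\,X\cap H)
\]
vanishes. By \eqref{ssa} and strict concavity, it is then the unique state of maximal entropy with its marginals on $X$ and $H$.

\begin{lemma}[Gluing]\label{lem-glue}
Suppose that $\sigma$ is locally vacuum near $\{h\leq3\}$, that $\tau$ is locally vacuum near $\{h\geq-3\}$, and that they agree near $\{|h|\leq3\}$. Then there is a state $\lambda$, locally vacuum near $M$ and Markov at the neck, with $\lambda_X=\sigma_X$ and $\lambda_H=\tau_H$. It is obtained from $\sigma$ by discarding sites and applying a channel at the neck.
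\end{lemma}
\begin{proof}
We use the merging construction of \cite{KFM}. Thicken $M,X,H$ slightly to $M^+,X^+,H^+$ by an ambient isotopy, and cut $M^+$ into $A,B,C,D$ at $h=-\frac12,0,\frac12$. One can grow a domain ending in $B$ until it contains $ABC$, without moving near $A$. So Lemma~\ref{lem-isotopy} gives $I(A:C|B)_\sigma=0$, and likewise $I(B:D|C)_\tau=0$.

Apply the Petz channels $B\to AB$ of $\sigma$ and $C\to CD$ of $\tau$ to $\sigma_{BC}=\tau_{BC}$. The channels commute, so the result $\lambda$ has marginals $\sigma_{ABC}$ and $\tau_{BCD}$, and $I(AB:D|C)_\lambda=0$. A ball of radius $R'$ misses $A$ or $D$, so $\lambda$ is locally vacuum on $M^+$. Lemma~\ref{lem-isotopy} then gives $\lambda_X=\sigma_X$ and $\lambda_H=\tau_H$.

We have $\Delta=0$ for $(X^+,H^+)$. Near any point, the pair $\{X,H\}$ coincides with the pair $\{X\cup H,X\cap H\}$. So each single-site move in the isotopy back to $(X,H)$ leaves $\Delta$ unchanged.
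\end{proof}

If $H$ is a disjoint union of balls, then $\lambda_H$ is a product, and the chain rule shows that $\lambda$ is also Markov at the neck of each ball separately.

Let $\Sigma(X)$ be the convex set of states on $X$ which extend to states that are locally vacuum near $X$. Put $s(\sigma)=S(\sigma)-S(\rho_X)$. A \define{collar enlargement} of $X$ is a domain obtained by adding $\partial X\times[0,1]$.

\begin{lemma}[Isomorphism]\label{lem-iso}
The set $\Sigma(X)$ does not depend on the collar used to define it. If $X'$ is a collar enlargement of $X$, then restriction $\Sigma(X')\to\Sigma(X)$ is an affine bijection which preserves $s$ and fidelity.
\end{lemma}
\begin{proof}
Let $\sigma$ be locally vacuum near $X$. Using a partition of unity, pass from a thin enlargement of $X$ to $X'$ in boundedly many steps, each of which pushes out a family of disjoint small bumps. Below each bump choose a disc-shaped neck outside $X$. Near these necks the state is $\rho$ by Corollary~\ref{cor-ball}, so we can glue on $\rho$. This extends $\sigma_X$ to a state which is locally vacuum near $X'$. The remaining claims follow from Lemma~\ref{lem-isotopy}.
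\end{proof}

Nearby domains have a common collar enlargement. Hence the sets $\Sigma(X)$ form a local system over any family of domains with uniform local bounds, including dilations. We call its parallel transport simply \define{transport}. Transport preserves $\rho$ and $s$, and commutes with restriction to a continuously moving subdomain.

A \define{$k$-tube} is a domain isotopic to a tubular neighbourhood of a round $k$-sphere, $1\leq k\leq d-1$. A \define{shell} is a $(d-1)$-tube. A domain is \define{flat} if it is isotopic to the product of a domain in $\bR^{d-1}$ with an interval. A tube or a flat domain is a collar enlargement of each of two disjoint parallel copies of itself.

\begin{lemma}[Sectors]\label{lem-sector}
\begin{enumerate}
\item If $\sigma$ is locally vacuum near $X$ and $\sigma_X$ is extreme in $\Sigma(X)$, then $X$ is uncorrelated with everything outside that neighbourhood.
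\item If $X$ is a tube or is flat, the extreme points $\rho^a$ of $\Sigma(X)$ have mutually orthogonal support projections $\Pi^a$. We call them \define{sectors}, or \define{labels}.
\item For such $X$, if $\sigma$ is locally vacuum near $X$ and $Z$ is a linear combination of the $\Pi^a$, then $Z\sigma Z^*$ is locally vacuum wherever $\sigma$ is.
\item For such $X$, the vacuum is a sector.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) An outside measurement decomposes $\sigma_X$ within $\Sigma(X)$.

(2) By (1), each extreme point restricts to a product on the two parallel copies $X_1,X_2$. The fidelity $F$ of two extreme points therefore satisfies $F\leq F^2$.

(3) The projections $\Pi^a$ for $X$, $X_1$ and $X_2$ agree on the support of $\sigma$, and a ball of radius $R'$ misses $X_1$ or $X_2$.

(4) By (3) and Corollary~\ref{cor-ball}, applied to a large ball, $\Pi^a\rho\,\Pi^a$ is proportional to $\rho$.
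\end{proof}

We write $A_k$ for the set of sectors of a $k$-tube. For $k\leq d-2$, the space of oriented round $k$-spheres is homotopy equivalent to the oriented Grassmannian of $(k+1)$-planes, which is connected and simply connected. For $k=d-1$ we use only the standard orientation, and the space is contractible. Thus transport identifies the sectors of every oriented round tube with $A_k$ canonically.

\section{Proof of Theorem~\ref{thmA}}\label{sec-A}

We first measure how much information a $1$-handle can carry. Use coordinates $(y,x)\in\bR^{d-1}\times\bR$, and let $Q=\{|y|\leq q,\ |x|\leq q\}$ with $q\geq3$. The \define{standard handle} is the partition $Q=BCD$ with
\[
B=B_+B_-=Q\cap\{|x|\geq1\},\qquad C=\{|x|<1,\ |y|\leq g(|x|)\}.
\]
Here $0<g\leq1$ is increasing, and is chosen so that $BC$ has smooth boundary in the interior of $Q$. Thus $C$ joins the two plates $B_\pm$, and $D$ is a belt around it. Put
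\[
\kappa=S(C|B)_\rho+S(C|D)_\rho\geq0 .
\]

\begin{lemma}\label{lem-kappa}
Let $E$ be a shell with $E\cap Q=CD$, and $Y$ a $1$-tube with $Y\cap Q=BC$, such that $E\sm C$ and $Y\sm C$ are balls. In the vacuum,
\begin{equation}\label{dual}
S(C|E\sm C)=-S(C|B),\qquad S(C|Y\sm C)=-S(C|D).
\end{equation}
Moreover
\begin{equation}\label{kappa}
e^\kappa=\sum_{a\in A_{d-1}}e^{s(a)}=\sum_{a\in A_1}e^{s(a)},
\end{equation}
and $\kappa$ is unchanged by grouping the sites into blocks.
\end{lemma}

In particular $\kappa$ is independent of $\ell$ and $q$. The first sum in \eqref{kappa} is by definition $\cD^2$.

\begin{proof}
Let $\Omega$ be a large ball. By Corollary~\ref{cor-ball}, any $X$ well inside $\Omega$ is uncorrelated with a purifier of $\rho_\Omega$, so $S(\Omega\sm X)=S(\Omega)+S(X)$. Hence $S(C|E\sm C)=-S(C|\Omega\sm E)$. The domain $M=\Omega\sm(E\sm C)$ is a shell, and two hemispheres in $B_\pm$ form a neck cutting off $C$. Glue $\rho$ to $\rho$ there. The result agrees with $\rho$ near $\partial\Omega$, so it is $\rho_M$ by Lemma~\ref{lem-iso}. Thus $S(C|\Omega\sm E)=S(C|B)$, which proves the first identity. The second is proved in the same way, with the neck $|y|=2$ in $D$.

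Every state in $\Sigma(E)$ is the vacuum on the balls $E\sm C$ and $CD$. By \eqref{ssa} and gluing, the maximum of $s$ on $\Sigma(E)$ is $S(C|D)_\rho-S(C|E\sm C)_\rho=\kappa$. Since the sectors are orthogonal, this maximum is also $\log\sum_ae^{s(a)}$, attained with weights $e^{s(a)-\kappa}$. The same argument applies to $Y$.

By Corollary~\ref{cor-ball}, blocking does not change which states are locally vacuum near a shell, so it does not change the sectors. Since $e^{-\kappa}$ is the weight of the vacuum in the state $\lambda\in\Sigma(E)$ of maximal entropy, it suffices to show that $\lambda$ also has maximal entropy on a thinner shell $E'\subset E$ made of blocks. Extend $\lambda$ to a collar. Write $E'=C'B'O$, where $C'\subset C$ is a small cap, $O$ is a cap far from $Q$, and $B'$ is the belt between them. By Lemma~\ref{lem-isotopy} for the blocked state, a channel on $B'$ thickens $B'O$ until it contains the neck of $E$. The Petz channel at that neck then restores $\lambda_{E'}$. So $I(O:C'|B')_\lambda=0$, as required.
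\end{proof}

\begin{lemma}\label{lem-sum}
Let $M$ be obtained by joining disjoint domains $X_1,X_2$ by a $1$-handle, and let $a_i$ be extreme in $\Sigma(X_i)$. The face $\Sigma(M)_{a_1,a_2}$ of states restricting to $a_1$ and $a_2$ contains a unique state which is Markov at a given neck across the handle. This state has maximal entropy, and its value of $s$ is $s(a_1)+s(a_2)$ plus a constant independent of the $a_i$. Every state in the face has entropy within $\kappa$ of the maximum.
\end{lemma}
\begin{proof}
The two sides of the neck are isotopic to $X_1$ and $X_2$, so their marginals are determined by the $a_i$. The first claims therefore follow from gluing. For the last, transport the handle to the standard one, with $Q$ inside a collar enlargement of $M$. The state on $M\sm C$ is $a_1\otimes a_2$ by Lemma~\ref{lem-sector}(1). By \eqref{ssa}, $S(C|M\sm C)$ lies between $-S(C|D)_\rho$ and $S(C|B)_\rho$.
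\end{proof}

A \define{$k$-pants} is a thin neighbourhood $P$ of a round $(k+1)$-ball with two round holes, in an oriented $(k+1)$-plane. It contains two inner tubes and one outer tube. It is a collar enlargement of any two of these joined by a $1$-handle.

\begin{definition}\label{def-grouplike}
The state $\omega$ is \define{grouplike in degree $k$} if a state in $\Sigma(P)$ with definite labels on two of the three tubes is determined by those labels. It is \define{grouplike} if this holds for $1\leq k\leq d-1$.
\end{definition}

\begin{proposition}\label{prop-group}
If $\omega$ is grouplike in degree $k$, then $A_k$ is an abelian group, and $s(a)=0$ for all $a\in A_k$. On a thickened $(k+1)$-ball with any number of holes, the measured outer label is the sum of the measured inner labels.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem-sum} there is a state with inner labels $a,b$. Measuring the outer tube gives states with the same inner labels, so there is only one outcome. Call it $a+b$. The space of pants is connected and the holes can be exchanged, so this operation is well defined and commutative. Extending $\rho^a$ over the second hole shows that the vacuum is a unit. With three collinear holes, gluing gives a state with any prescribed inner labels, and computing its outer label in two ways gives associativity. The labels $a$ and $a+b$ determine the state, and hence $b$. A finite cancellative monoid is a group. For more holes, transport them onto a line and use induction.

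The constant in Lemma~\ref{lem-sum} is zero, because $\rho_P$ is the only state with vacuum labels. Computing $s$ from two different pairs of tubes gives $s(a)+s(b)=s(a)+s(a+b)$. Take $b=0$.
\end{proof}

If $\omega$ has no particles, then $\kappa=0$ and $A_1$ is trivial, by \eqref{kappa}. Each face in Lemma~\ref{lem-sum} is then a point, so $\omega$ is grouplike. This proves the first assertion of Theorem~\ref{thmA}, and is the lattice counterpart of the argument with nested cylinders in \cite{JFY}.

When $A_k$ is a group, a character $\chi\in\widehat A_k$ gives a unitary $Z(\chi)=\sum_a\chi(a)\Pi^a$ on each oriented $k$-tube, extended by the identity off the supports of the sectors. For $k=1$ these are Wilson loops. We use them to dispose of the top degree.

\begin{proposition}\label{prop-dual}
If $\omega$ is grouplike in degree $1$, then it is grouplike in degree $d-1$.
\end{proposition}
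\begin{proof}
We first show that $s=0$ on $A_{d-1}$. Take a shell $E$, and a thin strand which crosses it once and forks into two at each end. Join the outer fork to the inner fork by two parallel $1$-handles $H,H'$, so that the strand and the handles form a planar theta shape, isotopic to a $1$-pants. The handles must cross $E$ again; where they do, we build them from a second copy of the sites. The result $M$ is an immersed domain. Lemmas~\ref{lem-isotopy} and~\ref{lem-glue} apply to it with the same proofs. It contains embedded $1$-tubes $Y$ (through the strand and $H$), $Y'$ (through the strand and $H'$), and $L$ (through $H$ and $H'$).

Let $\cK$ be the set of states on $M$ which extend to be locally vacuum near $M$ and are Markov at the neck of $H$ and at the neck of $H'$. Restriction $\cK\to\Sigma(E)$ is onto, by gluing. It is inverted by a fixed channel, and changes entropy by a constant.

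Let $\Lambda\in\cK$, extended near $M$. Proposition~\ref{prop-group} gives $Z_Y(\chi)\Lambda=Z_{Y'}(\chi)Z_L(\chi)\Lambda$. The tube $L$ can be pushed off $M$ into its neighbourhood. So conjugation by $Z_Y(\chi)$ and by $Z_{Y'}(\chi)$ give the same state on $M$. That state is Markov at both necks, since $Y$ avoids $H'$ and $Y'$ avoids $H$. By Lemma~\ref{lem-sector}(3) it lies in $\cK$. Hence $\widehat A_1$ acts on $\Sigma(E)$ by affine maps which preserve entropy. It therefore permutes $A_{d-1}$, preserving $s$.

Suppose that $\chi$ fixes the vacuum sector, so that $Z_Y(\chi)$ commutes with the corresponding $\Lambda$ on $M$. Condition $\Lambda$ on an eigenvalue of $Z_Y(\chi)$. The new state is locally vacuum and still has the vacuum label on $E$. Choose copies $E_0$ of $E$ and $Y_0$ of $Y$ which meet in the region $C$ of a standard handle. Because of the second copy of the sites, they meet nowhere else. By \eqref{ssa} and \eqref{dual},
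\[
S(C|Y_0\sm C)\geq-S(C|E_0\sm C)_\rho=S(C|B)_\rho .
\]
So the state on $Y_0$ has maximal entropy, and its label is uniformly distributed on $A_1$. Since $\chi$ takes a single value on this label, $\chi=1$. The orbit of the vacuum thus consists of $|A_1|=e^\kappa$ sectors with $s=0$. By \eqref{kappa} there are no others.

Now let $P$ be a $(d-1)$-pants, and let $M\subset P$ consist of two of its shells joined by a standard handle. There is a shell $E\subset P$, parallel to one of the two, with $E\cap M=C$. If both labels are the vacuum, then \eqref{ssa} and \eqref{dual} give $S(C|M\sm C)=S(C|B)_\rho$. All such states have the same entropy, so $\rho$ is the only one. In particular $\rho_P$ is extreme. By Lemma~\ref{lem-sum}, the maximum of $s$ on every face $\Sigma(M)_{a,b}$ is $0$.

Let $\sigma\in\Sigma(P)$ be extreme, and extend it to a collar enlargement $P^+$. By Lemma~\ref{lem-sector}(1), $P$ is uncorrelated with a purifier of $P^+$, so $S(P)+S(P^+)=S(P^+\sm P)$. The three shells of $P^+\sm P$ have definite labels, since measuring them decomposes $\sigma$. Their state is therefore a product of sectors. Subtracting the same identity for $\rho$ gives $2s(\sigma)=0$. Thus every extreme point of $\Sigma(M)_{a,b}$ has maximal entropy, and this face is a point.
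\end{proof}

We now extract a finite group from a state which is not grouplike. A \define{frame} is a connected flat domain $F\subset\bR^{d-1}\times[0,1]$, with a base point on its outer boundary and a chosen sector. Given frames $F_1,\dots,F_n$, attach them in order to a straight bar by short stalks, all inside $\bR^{d-1}\times[0,1]$. The result $F_1\natural\cdots\natural F_n$ is flat. Any sector of it which extends the given ones makes it a frame. Deleting summands gives subdomains, which we identify with smaller sums by sliding along the bar.

Let $J(F_1,F_2)$ be the set of sectors of $F_1\natural F_2$ which extend the given ones. By Lemma~\ref{lem-sum}, the Markov state is a mixture of these sectors with weights $e^{S(j)-S_{\max}}\geq e^{-\kappa}$. Hence
\[
|J(F_1,F_2)|\leq e^\kappa .
\]
If $F_i'$ is a sum containing $F_i$, then the Markov state on $F_1'\natural F_2'$ restricts to the Markov state on $F_1\natural F_2$. So $J(F_1',F_2')\to J(F_1,F_2)$ is onto, and pushes the weights forward to the weights.

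Choose $F_1,F_2$ for which $|J(F_1,F_2)|$ is maximal. Let $F=F_1\natural F_2$, with any sector $\phi\in J(F_1,F_2)$, and put $\Gamma=J(F,F)$.

\begin{lemma}\label{lem-gamma}
The set $\Gamma$ has a group structure for which every sector of $F\natural F\natural F$ extending the three copies of $\phi$ has pairwise labels satisfying $\gamma_{13}=\gamma_{12}\gamma_{23}$. The Markov weights on $\Gamma$ are uniform. If $\Gamma$ is trivial, then $\omega$ is grouplike.
\end{lemma}
\begin{proof}
The set $\Gamma$ surjects onto $J(F_1,F_2)$, so it has the maximal size. Fix $\gamma_{12}$, and regard $F\natural F$ as a frame. By maximality, both surjections $\gamma_{13},\gamma_{23}:J(F\natural F,F)\to\Gamma$ are bijections. This defines a product for which left multiplications are bijective and preserve the weights. By symmetry, right multiplications are bijective. Surjectivity gives a sector on four copies of $F$ with any prescribed $\gamma_{12},\gamma_{23},\gamma_{34}$, and computing $\gamma_{14}$ gives associativity. So $\Gamma$ is a group, and the weights are uniform.

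Suppose that $\Gamma$ is trivial, and let $k\leq d-2$. Then $k$-tubes are flat, so the two inner labels determine a state on a $k$-pants. Wrapping the pants around a round $(k+1)$-sphere shows that its three tubes can be permuted by isotopy. So $\omega$ is grouplike in degree $k$. Proposition~\ref{prop-dual} gives degree $d-1$.
\end{proof}

The labels in $\Gamma$ behave like a lattice gauge field. We remove it by placing a frame in every cube and aligning the frames.

\begin{proposition}\label{prop-higgs}
There is a liquid state $\omega'$ with $\kappa(\omega')\leq\kappa(\omega)-\log|\Gamma|$, from which $\omega$ is obtained by a circuit, the gauging of an ordinary on-site $\Gamma$ symmetry, and another circuit.
\end{proposition}
\begin{proof}
\emph{Step 1: inserting frames.} For $v\in\bR^d$, put a small translate $F_v$ of $F$ in the ball $b_v$ of radius $1/100$, with its stalk reaching $\partial b_v$. Call the rest of $b_v$ the \define{core}. Glue $\rho$ to $\phi$ at a neck in the stalk. Dilating the channel of Lemma~\ref{lem-glue} gives an isometry $W_v$ on $b_v$, with an ancilla at $v$. It takes a state which is locally vacuum near $b_v$ to one which is locally vacuum there except in the core, and which has label $\phi$ on $F_v$.

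\emph{Step 2: the gauge field.} For $|v-w|\geq1/2$, let $\Omega_{vw}$ be a smoothed $1/10$-neighbourhood of the segment $[v,w]$, minus the two cores. If $w-v$ points along the bar, then $\Omega_{vw}$ contains $F_v\natural F_w$, and so carries a measurement $\gamma_{vw}$ with values in $\Gamma$. The space of pairs $(v,w)$ is homotopy equivalent to $S^{d-1}$, which is simply connected. So transport defines the distribution of $\gamma_{vw}$ for all pairs. It is measured on a \define{link}: a thin parallel layer of $F_v$, joined by a thin arc to a layer of $F_w$.

Suppose that three frames form a right isosceles triangle with legs $[v_1,v_2]$ and $[v_2,v_3]$ of length one, and that the state is locally vacuum near the thickened triangle except in the cores. If $\gamma_{12}$ and $\gamma_{23}$ are definite, then $\gamma_{13}=\gamma_{12}\gamma_{23}$. Indeed, this is true when the frames are lined up along the bar. It remains true under transport, first as the middle frame is lifted away from the bar, and then as the positions are rotated and rescaled.

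Now divide $\bR^d$ into unit cubes, take $\ell$ to be an integer, and name each cube by its centre. For each pair of adjacent cubes, ordered in the positive direction, choose a link inside the two cubes whose arc is straight near their common face. Using different layers of the frames, and general position for the arcs, we make all links disjoint. Let $\Pi_{vw}^\gamma$ be their sector projections.

Let $K$ be a box, and let $\psi$ purify $\rho$ on a large ball containing it. For a connected set $\cF$ of cubes of $K$ and $u\in\Gamma^\cF$, let $\psi_{\cF,u}$ be the normalization of
\[
\prod_{\text{links }vw\text{ in }\cF}\Pi_{vw}^{u_v^{-1}u_w}\ \prod_{v\in\cF}W_v\,\psi .
\]
If we measure all links in $\prod_{v\in K}W_v\psi$, the triangle relation shows that the outcomes have trivial holonomy around each square, and hence around each loop. The same holds with $\cF$ in place of $K$, since the omitted $W_v$ act away from the links in $\cF$.

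\emph{Step 3: adding one frame is a local isometry.} Let $v\notin\cF$ be adjacent to $w\in\cF$. Let $X$ be a thin neighbourhood of the union of $b_v$ and the link between $v$ and $w$. It is isotopic to $F_w$, and $\psi_{\cF,u}$ restricts to its sector $\rho_X^\phi$. Take any unit vector in the support of $\rho^\phi_X$. Since $b_v$ can be retracted into the arc, Lemma~\ref{lem-isotopy} shows that its state on the union of $b_v$ and the link is Markov at a neck in the arc. Applying $W_v$ preserves this. By Lemma~\ref{lem-gamma}, the link label is then uniformly distributed. Therefore the operators
\[
V^\gamma=|\Gamma|^{1/2}\,\Pi^\gamma W_v\big|_{\supp\rho_X^\phi}
\]
are isometries with orthogonal ranges. They act within the cubes $v$ and $w$. By flatness, the label of this link determines the labels of the other links at $v$. So, for the appropriate $\gamma$,
\begin{equation}\label{add}
\psi_{\cF\cup v,\,u}=V^\gamma\,\psi_{\cF,u}.
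\end{equation}
By induction, all the vectors $\psi_{\cF,u}$ are defined, and they occur in $\prod_{v\in\cF}W_v\psi$ with equal amplitudes. The marginals of $\psi_{K,1}$ stabilize as $K$ grows. Let $\omega'$ be their limit, regarded as a state on the lattice of cubes.

For $g\in\Gamma$, extend $\sum_\gamma V^{\gamma'}(V^\gamma)^*$ to a unitary $U_v(g)$ on the two cubes. Here $\gamma'$ is $\gamma g$ or $g^{-1}\gamma$, according to the direction of the link. By \eqref{add}, $U_v(g)$ replaces $u_v$ by $u_vg$. Controlling these unitaries on ancillas in uniform superposition gives a circuit from $\psi_{K,1}$ to $\sum_u|u\rangle\otimes\psi_{K,u}$. This vector is invariant under $u\mapsto gu$. Its gauging is $\sum_u|\partial u\rangle\otimes\psi_{K,u}$. Gates controlled by the $\Pi^\gamma_{vw}$ erase $\partial u$ on the interior faces. Discarding the outer faces leaves $\prod_vW_v\psi$, with the links between boundary cubes measured. Undoing the $W_v$ and letting $K$ grow gives $\omega$.

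\emph{Step 4: $\omega'$ is liquid.} Let $K_0$ be a box well inside $K$, and put $\cF=K\sm K_0$. By \eqref{add}, starting from one adjacent cube $w$, all frames of $K_0$ can be added by an isometry on a neighbourhood of the union of $K_0$ and one link to $w$. This domain is isotopic to $F_w$, and $\psi_{\cF,1}$ is extreme on it. By Lemma~\ref{lem-sector}(1), $K_0$ is then uncorrelated, in $\psi_{K,1}$, with everything more than two cubes away. This gives (A0).

For (A1), group the cubes into blocks of any size, and let $C$ be a block. Choose $K_0$, made of blocks, so large that $\psi_{\cF,1}$ is the vacuum on the neighbourhood of $C$ required by (A1) for $\omega$ at this block size. Let $BD$ be an admissible partition whose radius covers $K_0$ and one more layer of blocks. By \eqref{ssa}, the quantity
\begin{equation}\label{four}
S(C|B)+S(C|D)=\bigl(S(BC)-S(D)\bigr)+\bigl(S(CD)-S(B)\bigr)
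\end{equation}
vanishes in $\psi_{\cF,1}$. Choose a signed coordinate vector $e$ with $\xi(e)>0$. Working in the direction $e$, we add the missing frames of $B$ by an isometry within $B$. Working in the direction $-e$, we add those of $D$ within $D$. The frames of $C$ can then be added either within $BC$ or within $CD$, and both choices give $\psi_{K,1}$. The first choice preserves the first bracket in \eqref{four}, and the second preserves the second. So \eqref{four} vanishes in $\omega'$.

\emph{Step 5: $\kappa$ decreases.} Draw a large standard handle $Q=BCD$ on the lattice of cubes, with $q=5$. Let $B_0,D_0$ be the parts of $B,D$ in the cylinder $q=3$. Let $\cF$ consist of the cubes of $K$ outside the cylinder $q=4$. The missing frames of $B_\pm$ can be added vertically within $B_\pm$, and those of $D$ horizontally within $D$. Those of $C$ can be added in either way. As in Step 4, \eqref{four} takes the value $\kappa(\omega')$ in $\psi_1:=\psi_{\cF,1}$. Also $S(B)=S(B_+)+S(B_-)$ in $\psi_1$, because this holds in $\omega'$.

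Let $\psi_g=\psi_{\cF,u}$, where $u=g$ on $B_+$ and $u=1$ elsewhere. Each $\psi_g$ is the vacuum on $B_0CD_0$. It is obtained from $\psi_1$ by unitaries $U_v(g)$ within $B_+$, and also by unitaries $U_v(g^{-1})$ outside $B_+$. So the $\psi_g$ have the same marginal on $B_+$, the same marginal on $B_-$, and the same entropy on $BC$. Their marginals on $BC$ are orthogonal: add the frames of $B_+$ from above and those of $B_-C$ from below, and read off $g$ from a link between them. The average $\sigma$ of the states $\psi_g$ therefore satisfies
\[
S(C|B)_{\psi_1}+\log|\Gamma|\leq S(C|B)_\sigma\leq S(C|B_0)_\rho .
\]
Here the first inequality uses $S(B)_\sigma\leq S(B_+)+S(B_-)$. Adding $S(C|D)_{\psi_1}\leq S(C|D_0)_\rho$, and using that $\kappa(\omega)$ is unchanged by blocking, gives $\kappa(\omega')+\log|\Gamma|\leq\kappa(\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The first assertion was proved above. If $\omega$ is not grouplike, then $|\Gamma|\geq2$ by Lemma~\ref{lem-gamma}, and we replace $\omega$ by the state $\omega'$ of Proposition~\ref{prop-higgs}. Since $\kappa\geq0$, this process stops, and $\sum_i\log|\Gamma_i|\leq\kappa(\omega)=\log\cD^2$.
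\end{proof}

\section{Proof of Theorem~\ref{thmB}}\label{sec-B}

Let $\omega$ be grouplike, and let $K$ be a large box of unit cubes. We will build $\sqrt\rho$ on a neighbourhood of each skeleton $K^{(k)}$ in turn.

For a subcomplex $Y\subset K$, convolve the $\ell^\infty$-distance from $Y$ with a bump function of radius $10^{-3}$. Let $N_t(Y)$ be the set where the result is at most $t$, for $0.05\leq t\leq0.2$. On these level sets the gradient is an average of vectors $\pm e_i$, where the sign is that of $\sin2\pi x_i$. So $N_t(Y)$ is a domain, and the vector field $\nabla\sum_i\sin^2\pi x_i$ points out of it. The zeros of this field are the centres of the cells. Over the middle of a maximal cell, $N_t(Y)$ is the product of the cell with a disc. Put $N_k=N_{0.2}(K^{(k)})$. We need two geometric facts.
\begin{itemize}
\item[(G1)] For $k\geq1$, necks over the spheres of radius $0.1$ about the centres of the $k$-cells $f$ write $N_k=X\cup\bigsqcup_fH_f$, with each $H_f$ a ball. Sliding along the vector field is an isotopy from $N_{k-1}$ to $X$.
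\item[(G2)] If $Y'$ is an elementary collapse of $Y$, then $N_t(Y)$ shrinks to $N_t(Y')$ by an isotopy near the collapsed cell. Indeed, the region between them contains two zeros, joined by a single transverse trajectory. Cancel them as in \cite[Theorem~5.4]{Mil}, and slide.
\end{itemize}
Only finitely many local figures occur, so $\ell$ can be fixed independently of $K$.

Put $\Psi_k=\sqrt{\rho_{N_k}}$. By Corollary~\ref{cor-ball}, $\Psi_0$ is a product over the vertices, so a circuit prepares it. By the same corollary, $\Psi_d$ restricts to $\omega\otimes\bar\omega$ away from $\partial K$. It remains to pass from $\Psi_{k-1}$ to $\Psi_k$.

Glue $\rho$ to $\rho$ along the necks of (G1), and call the result $\lambda$. We use the same letter for its restriction to $N_k$, and put $\Phi=\sqrt{\lambda}$. By Lemma~\ref{lem-isotopy} and \eqref{markov}, a circuit takes $\Psi_{k-1}$ to $\sqrt{\rho_X}$, and then to $\Phi$. If $k=d$, then $\lambda=\rho_{N_d}$ by Corollary~\ref{cor-ball}, and we are done.

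Assume that $k<d$. In each oriented $(k+1)$-cell $c$, take the points at distance between $0.09$ and $0.16$ from $\partial c$, and thicken by $0.06$ in the normal directions. This gives disjoint tubes $T_c\subset N_k$. Identify their sectors with $A_k$ by shrinking them to round spheres in $c$. Their labels form a random cochain $z\in C^{k+1}(K;A_k)$. Each $T_c$ has a parallel copy just outside $N_k$, so its sector projections commute with $\lambda$. For $u\in C_{k+1}(K;\widehat A_k)$ put $Z(u)=\prod_cZ_c(u_c)$, where $Z_c$ acts on $T_c$. The next two lemmas show that $\partial u$ can be read off locally from $Z(u)\Phi$.

\begin{lemma}\label{lem-detect}
Let $f$ be a $k$-face of $c$, and let $P_f$ be the support projection of the marginal of $\Phi$ on $\cH_{H_f}\otimes\bar\cH_{H_f}$. Then $z_c$ is uniformly distributed, and $P_fZ_c(\chi)\Phi=0$ for $\chi\neq1$.
\end{lemma}
\begin{proof}
Write $N_k=OBC$, with $B=H_f\cap X$ and $BC=H_f$. Then $I(O:C|B)_\lambda=0$. The tube $Y=N_{0.2}(\partial c)$ is the union of the balls $H_f$ and $Y\sm C$, and $\lambda_Y$ is Markov. So $\lambda_Y$ has maximal entropy in $\Sigma(Y)$. By Proposition~\ref{prop-group} it is the uniform mixture of the sectors. These all agree on $Y\sm C$, so $Z=Z_c(\chi)$ satisfies $\Tr_C(Z\lambda_Y)=0$.

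By \eqref{markov}, this says that the operator $\Tr_C(Z\rho_{BC}\rho_B^{-1})$ annihilates $\lambda_{Y\sm C}$. It then annihilates the extension $\mu=\lambda_{OB}$ of $\lambda_{Y\sm C}$. Using \eqref{markov} again, $\Tr_C(Z\lambda)=0$.

Let $x,y$ be operators on $O$. The decomposition in \eqref{markov} gives $\sqrt\lambda\,y\sqrt\lambda=\lambda y'$, where $y'=\mu^{-1/2}y\mu^{1/2}$ acts on $OB$. Hence
\[
\langle\Phi,\,(x\otimes y^{\mathsf T})Z\Phi\rangle=\Tr\bigl(xZ\sqrt\lambda\,y\sqrt\lambda\bigr)=\Tr(y'x\,Z\lambda)=0 .
\]
So no operator on $\cH_O\otimes\bar\cH_O$ has a nonzero matrix element between $\Phi$ and $Z\Phi$. Equivalently, their marginals on the complementary factor have orthogonal supports.
\end{proof}

\begin{lemma}\label{lem-read}
For each $k$-cell $f$ and each $\chi\in\widehat A_k$ there is a projection $P_f^\chi$, acting within bounded distance of $f$, which fixes $Z(u)\Phi$ if $(\partial u)_f=\chi$ and annihilates it otherwise.
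\end{lemma}
\begin{proof}
Let $c\neq c'$ contain $f$, and orient them so that $f$ cancels in $\partial(c+c')$. Rotating $c'$ about $f$ into the plane of $c$ turns a neighbourhood of $\partial c\cup\partial c'$ into a domain isotopic to a pants. By Proposition~\ref{prop-group},
\begin{equation}\label{pair}
Z_c(\chi)Z_{c'}(\chi)\Phi=U\Phi,
\end{equation}
where $U$ is a unitary on a thin tube along $\partial(c+c')$. This tube misses $H_f$ and all the tubes $T_{c''}$.

When $k\leq d-2$ we must compare the two orientations $c,\bar c$ of a cell. Reversal induces a fixed permutation of $A_k$, and we claim that it is $a\mapsto-a$. At an interior cell $f$, choose three cells $c_1,c_2,c_3$ inducing the same orientation on $f$. Apply \eqref{pair} to the pairs $(c_1,\bar c_2)$, $(c_2,\bar c_3)$ and $(c_1,\bar c_3)$. We find that $W=Z_{c_2}(\chi)Z_{\bar c_2}(\chi)$ acts on $\Phi$ as a unitary supported off $H_f$, so $P_fW\Phi=W\Phi$. But $W$ is a function of $z_{c_2}$. Expanding it in characters, Lemma~\ref{lem-detect} shows that this function is constant. Its value on the vacuum is $1$, which proves the claim.

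Fix a cell $c$ containing $f$, and orient $f$ as part of $\partial c$. The tubes of cells which do not contain $f$ miss $H_f$. So \eqref{pair} gives $Z(u)\Phi=U'Z_c((\partial u)_f)\Phi$ for a unitary $U'$ supported off $H_f$. By Lemma~\ref{lem-detect}, $P_f$ fixes this vector if $(\partial u)_f$ is trivial, and annihilates it otherwise. Take $P_f^\chi=Z_c(\chi)P_fZ_c(\chi)^*$.
\end{proof}

\begin{lemma}\label{lem-flat}
In the state $\lambda$, the cochain $z$ is always a coboundary. The outcome $z=0$ occurs, and conditioning on it gives $\rho_{N_k}$.
\end{lemma}
\begin{proof}
Collapse $K$ to a vertex, removing cells in order of decreasing dimension. At some stage we reach a collapsible complex $K'$ with $K^{(k)}\subset K'\subset K^{(k+1)}$. Suppose that an outcome $z$ vanishes on the cells of $K'$, and let $\lambda^z$ be the conditional state. It is locally vacuum near $N_k$, and it is the vacuum on the union of the tubes $T_c$ with $c\subset K'$. Each of these tubes contains a neck of $N_{0.05}(K')$. Gluing in $\rho$ gives a state which is locally vacuum near $N_{0.05}(K')$. By (G2), Lemma~\ref{lem-isotopy} and Corollary~\ref{cor-ball}, it is the vacuum there. So $\lambda^z$ is the vacuum on $N_{0.05}(K^{(k)})$, and hence on $N_k$. In particular $z=0$.

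By Lemma~\ref{lem-read}, the Fourier coefficient $\langle\Phi,Z(u)\Phi\rangle$ of the distribution of $z$ vanishes unless $u$ is a cycle. So the distribution is invariant under adding coboundaries. Since $H^{k+1}(K';A_k)=0$, every outcome differs by a coboundary from one which vanishes on $K'$, and that outcome is $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Put an ancilla with basis $\widehat A_k$ on each $(k+1)$-cell, in uniform superposition. Controlled gates $Z_c$ take $\Phi$ to
\[
\Theta=\sum_u|u\rangle\otimes Z(u)\Phi .
\]
By Lemma~\ref{lem-flat}, $Z(u)\Phi$ depends only on $\partial u$, so $\Theta$ has the form \eqref{gauge}. Its gauging is $\sum_u|\partial u\rangle\otimes Z(u)\Phi$. A circuit of gates controlled by the $P_f^\chi$ erases the first factor. What remains is $\sum_uZ(u)\Phi$. This is proportional to the projection of $\Phi$ onto $z=0$, and hence to $\Psi_k$, by Lemma~\ref{lem-flat}.

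All depths and ranges are independent of $K$. Pass to a sequence of boxes along which all gates and intermediate states converge. The limit of $\Theta$ is symmetric. For $k<d-1$, this is because every cycle agrees with a finite cycle on any bounded set. For $k=d-1$, the symmetry acts on $\Theta$ as $\prod_cZ_c(\chi)^{-1}$, which by Proposition~\ref{prop-group} acts as a unitary on a shell along $\partial K$.

This proves the first assertion. The second follows by applying Theorem~\ref{thmA} to $\omega$, and its complex conjugate to $\bar\omega$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
We recall from \cite{TVV} how to implement \eqref{gauge} on a box. If $G$ is abelian, compute $\partial u$ into fresh ancillas and measure $u$ in the Fourier basis. The outcome is a character which is trivial on cycles, and hence is a character of $\partial u$. Single-site phases cancel it.

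If $j=d$ and $G$ is solvable, let $N$ be a nontrivial abelian normal subgroup, with a section $\varsigma:G/N\to G$. Write $u_c=n_c\,\varsigma(q_c)$. Gauge $n$. Use gates controlled by $q$ to replace $(\partial n)_f$ by $(\partial u)_f\,\varsigma((\partial q)_f)^{-1}\in N$. Then gauge $q$, by induction.

The proof of Theorem~\ref{thmB} therefore prepares $\Psi_d$ for the grouplike state of Theorem~\ref{thmA}, with one round of measurement for each nontrivial $A_k$. Discard the conjugate layer. For each remaining circuit or gauging, the output on a finite set depends only on the input on a larger finite set. So sufficiently large boxes give the required marginal of $\omega$ exactly. If $\omega$ has no particles, only the rounds $k=2,\dots,d-2$ occur.
\end{proof}

\end{document}
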